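# Exponential convergence of hp boundary elements and edge elements for Maxwell's equations on polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every Lipschitz polyhedron, the hp Galerkin method for the electric field integral equation (EFIE) on geometric meshes converges like $\exp(-\gamma N^{1/4})$, where $N$ is the number of unknowns. The hp edge element method for the Maxwell source and eigenvalue problems converges like $\exp(-\gamma N^{1/5})$. The proof has two main parts. First, both methods are stable as soon as $(h/p)\sqrt{\log(2p\rho)}$ is small, where $\rho$ is the largest aspect ratio in the mesh. Second, Maxwell fields in polyhedra satisfy anisotropic analytic estimates. We also prove stability of the isogeometric EFIE method without quasi-uniformity of the knots.

## 1. Introduction

Dölz, Kurz, Schöps and Wolf [DKSW] proved that spline discretizations of the EFIE are stable under quasi-uniformity assumptions on the knots. They obtained high convergence orders when the surface current is patchwise smooth. On a scatterer with edges, however, the current is singular and these orders are lost.

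For scalar problems the remedy is to raise the degree on meshes that are graded geometrically and anisotropically towards the edges. This gives exponential convergence; see [HMS] for boundary elements on screens and [BG, SS] for finite elements in polyhedra. To my knowledge, the best results for Maxwell's equations are the following.

- **EFIE.** Bespalov, Heuer and Hiptmair [BHH] proved hp stability on shape-regular meshes. Bespalov and Nicaise [BN] proved stability on anisotropic meshes for lowest-order elements and algebraic grading with exponent less than 3. The known rates on polyhedra are algebraic [BeH, BN].
- **Edge elements.** Discrete compactness is known for the p-version on a fixed mesh [BCDDH], and for fixed degree on certain anisotropic meshes [BCD, Lo].
- **Exponential convergence.** It is known in polygons, for a regularized formulation [CDS].
- **Regularity.** Costabel, Dauge and Nicaise [CDN] proved anisotropic analytic regularity in polyhedra for $H^1$ solutions of coercive elliptic problems. Maxwell fields are in general not in $H^1$.

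Thus two things were missing: stability when the degree and the aspect ratio grow together, and analytic regularity. Theorems 1 and 2 supply them. Theorem 3, the main result, is exponential convergence.

The use of regular potentials and polynomial liftings follows [BHH, BCDDH]. The logarithm arises as in the Brezis–Gallouet inequality [BrG]. Differentiation along an edge on nested sets follows [MN, CDN].

## 2. Setting and results

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain with boundary $\Gamma$ and normal $\nu$, and let $\kappa>0$. We treat two problems together, on a set $M$ of dimension $n$. All pairings are sesquilinear.

**Boundary elements ($n=2$, $M=\Gamma$).** Let $X=H^{-1/2}(\operatorname{div}_\Gamma,\Gamma)$, normed by the $H^{-1/2}(\Gamma)$ norms of $j$ and $\operatorname{div}_\Gamma j$. With $S_\kappa$ the Helmholtz single layer potential, put
$$a(j,j')=\langle S_\kappa \operatorname{div}_\Gamma j,\operatorname{div}_\Gamma j'\rangle-\kappa^2\langle S_\kappa j,j'\rangle .$$
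We identify $j$ with the 1-form $u=\nu\times j$, so that $\operatorname{div}_\Gamma j=\pm du$. We use the following standard facts [BH]: $S_0$ is coercive on $H^{-1/2}(\Gamma)$; the operator $S_\kappa-S_0:H^{-1/2}(\Gamma)\to H^{1/2}(\Gamma)$ is compact; and $\|d\psi\|_X\lesssim\|\psi\|_{H^{1/2}(\Gamma)}$.

**Finite elements ($n=3$, $M=\overline\Omega$).** Let $X=H_0(\operatorname{curl},\Omega)$, again viewed as a space of 1-forms, and put
$$a(u,v)=(\operatorname{curl}u,\operatorname{curl}v)-\kappa^2(u,v).$$

In both cases $\kappa$ is *non-resonant* if $a(u,\cdot)=0$ implies $u=0$. The continuous problem is then well posed.

### Stability

Suppose that $M$ is divided into finitely many fixed patches $G_i(\Omega_i)$, where $\Omega_i\subset\mathbb R^n$ is a compact convex polytope and $G_i$ is a smooth embedding. An element is a set $K=G_i(F(B))$. Here $B=\prod_{k=1}^n[0,h_k]$ is a box and $F:B\to\Omega_i$ is an injective multilinear map with
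$$|DF|\le\Theta,\qquad |DF^{-1}|\le\Theta. \tag{1}$$
Meshes are conforming: elements meet in common faces, on which their parametrizations differ by an affine map. Let $h$ be the largest side of any box, and $\rho$ the largest ratio of two sides of one box.

Let $\mathcal N_p$ consist of the forms $\sum w_i\,dx_i$ on $B$ with $w_i$ of degree at most $p-1$ in $x_i$ and at most $p$ in each other variable. Let $X_{hp}\subset X$ consist of the tangentially continuous forms whose pullback to every box is in $\mathcal N_p$. These are the Raviart–Thomas elements for $n=2$ and the Nédélec elements for $n=3$. We assume $p\ge2$, but $p=1$ is allowed if all maps $F$ are affine. Put
$$\ell=\log(2p\rho),\qquad \eta=\frac hp\sqrt\ell .$$

**Theorem 1 (stability).**

(a) Let $\kappa$ be non-resonant. There are $\eta_0,C>0$, depending only on $\kappa$, $\Theta$ and the patches, with the following property. If $\eta\le\eta_0$, the Galerkin problem in $X_{hp}$ is uniquely solvable and
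$$\|u-u_{hp}\|_X\le C\inf_{v\in X_{hp}}\|u-v\|_X .$$

(b) Let $n=3$. Along any sequence of spaces with $\eta\to0$, the $k$-th positive Galerkin eigenvalue of $\operatorname{curl}\operatorname{curl}$ converges to the $k$-th positive exact eigenvalue, for every $k$.

(c) Let $n=2$ and $\Omega_i=[0,1]^2$. Give each patch two $p$-open knot vectors with interior multiplicities at most $p$, matching across interfaces. Then (a) holds for the div-conforming spline space of [DKSW]. Here $h$ and $\rho$ refer to the mesh of knot lines, and $\eta_0,C$ may also depend on $p$.

So the aspect ratio may be exponentially large in $(p/h)^2$. In particular, every algebraic grading is allowed.

### Regularity

Now let $\Omega$ be a Lipschitz polyhedron. We consider two kinds of solution.

**(S) Scattering, $n=2$.** The incident field solves $\operatorname{curl}\operatorname{curl}E^{\rm inc}=\kappa^2E^{\rm inc}$ near $\Gamma$, and $j\in X$ solves the EFIE $a(j,\cdot)=\kappa^2\langle E^{\rm inc},\cdot\rangle$. The total field
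$$E=E^{\rm inc}+S_\kappa j+\kappa^{-2}\nabla S_\kappa\operatorname{div}_\Gamma j$$
has zero tangential trace on both sides of $\Gamma$. Let $D$ be either side, and put $f=0$.

**(C) Cavity, $n=3$.** The field $u=E\in X$ solves $\operatorname{curl}\operatorname{curl}E-\kappa^2E=f$, with $f$ analytic on $\overline\Omega$. This includes eigenfunctions. Let $D=\Omega$.

Fix a simplicial triangulation $\mathcal T$ of $M$, and let $\Sigma$ be the union of its edges. Write $r(x)$ for the distance to $\Sigma$, $R(x)$ for the distance to the vertices, and $\tau(x)$ for the unit direction of a nearest edge. Put
$$U_c(x)=\{\zeta+t\tau(x):\ \zeta\in\mathbb C^3,\ |\zeta|<c\,r(x),\ t\in\mathbb C,\ |t|<c\,R(x)\}.$$

**Theorem 2 (analytic regularity).** Let $V$ be the restriction to $D$ of $E$ or of $H=\operatorname{curl}E$. There are $\alpha\in(0,1)$ and $c,C>0$ such that, for every $x\in\overline D\setminus\Sigma$ within distance $c$ of $M$, the field $V$ continues holomorphically from $x$ to $x+U_c(x)$ and satisfies $|V|\le C\,r(x)^{\alpha-1}$ there. In particular, with a larger $C$,
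$$|\partial^\beta\partial_\tau^kV(x)|\le C^{1+|\beta|+k}\,\beta!\,k!\;r^{\alpha-1-|\beta|}R^{-k}.$$

### Exponential convergence

Each simplex of the barycentric subdivision of $\mathcal T$ is an affine image of
$$T=\{1\ge x\ge y\ge z\ge0\}.$$
The points $(0,0,0)$, $(1,0,0)$, $(1,1,0)$, $(1,1,1)$ are sent to a vertex and to the barycentres of an edge, a triangle and a tetrahedron of $\mathcal T$. For $n=2$, omit $z$.

Fix $\sigma\in(0,1)$ and cut $T$ along $x=\sigma^k$ and $y=\sigma^k$ for $1\le k\le L$. Split each resulting cell into one hexahedron (quadrilateral) per vertex, by inserting the vertex averages of its edges, its faces and the cell itself. The images of these elements form the *geometric mesh* with $L$ layers.

**Theorem 3 (exponential convergence).** Fix $\mu>0$ and use degree $p$ on the geometric mesh with $L=\lceil\mu p\rceil$ layers. Let $N=\dim X_{hp}$, and let $\kappa$ be non-resonant. There are $C,\gamma>0$ such that, for all sufficiently large $p$, the Galerkin solution exists, is unique, and satisfies
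$$\|j-j_{hp}\|_{H^{-1/2}(\operatorname{div}_\Gamma,\Gamma)}\le Ce^{-\gamma N^{1/4}}\quad\text{in case (S)},$$
$$\|E-E_{hp}\|_{H(\operatorname{curl},\Omega)}\le Ce^{-\gamma N^{1/5}}\quad\text{in case (C)}.$$
Each positive Maxwell eigenvalue of $\Omega$ and its eigenspace are also approximated with error at most $Ce^{-\gamma N^{1/5}}$, with constants depending on the eigenvalue. There are no spurious modes.

The constants are not explicit in $\kappa$, and exact integration is assumed. Screens and simplicial elements are not treated. I do not know whether the logarithm in Theorem 1 is necessary.

## 3. The commuting interpolant

On $[-1,1]$, let $Q$ be the $L^2$ projection onto polynomials of degree at most $p-1$. Define $Pg$ by $(Pg)'=Qg'$ and $Pg(-1)=g(-1)$. Equivalently, $Pg$ has degree at most $p$, and has the same endpoint values as $g$ and the same moments up to degree $p-2$.

**Lemma 4.** For $A=I-P$ or $A=I-Q$, uniformly in $p$,
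$$\|Ag\|\lesssim p^{-1}\|g'\|,\qquad \|Ag\|^2\lesssim p^{-1}\|g\|\,\|g'\| . \tag{2}$$

*Proof* (compare [GHM]). Expand in Legendre polynomials: $g=\sum a_k\mathsf L_k$ and $g'=\sum(2k+1)\beta_k\mathsf L_k$. Then $a_k=\beta_{k-1}-\beta_{k+1}$ for $k\ge1$, and
$$g-Pg=-\beta_p\mathsf L_{p-1}-\beta_{p+1}\mathsf L_p+\sum_{k>p}a_k\mathsf L_k .$$
Since $\|\mathsf L_k\|^2=2/(2k+1)$, the first estimate follows for both operators. The second follows for $Q$, because $\|g-Qg\|\le\|g\|$. For $P$, we also use
$$|\beta_m|^2=\sum_{k=m+1,m+3,\dots}\big(|\beta_{k-1}|^2-|\beta_{k+1}|^2\big)\le\sum_{k\ge1}|a_k|\big(|\beta_{k-1}|+|\beta_{k+1}|\big)\lesssim\|g\|\,\|g'\| .\qquad\blacksquare$$

On a box, define $\Pi$ on a form $\sum w_I\,dx_I$ by applying to $w_I$ the operator $Q_i$ in each variable $i\in I$ and $P_i$ in each other variable. Then $\Pi$ projects 1-forms onto $\mathcal N_p$. On smooth forms it commutes with $d$, with traces on faces, and with scalings, reflections and permutations of the coordinates.

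The polynomial $Pg$ is the $L^2$ projection of $g$ onto degree $p-2$, plus a combination of $\mathsf L_{p-1}$ and $\mathsf L_p$ fixed by the endpoint values. Hence $\|Pg\|_\infty\lesssim p^2\|g\|_{L^1}+|g(-1)|+|g(1)|$. Also $\|Qg\|_\infty\lesssim p^2\|g\|_{L^1}$. Therefore
$$\|(\Pi w)_I\|_\infty\lesssim p^{2n}\max_S\frac1{|S|}\int_S|w_I| . \tag{3}$$
Here $S$ runs over the faces of $B$ of every dimension, including $B$, that contain all directions in $I$.

We write $\square=[0,1]^n$ and $\hat\partial_i=h_i\partial_i$. Norms marked with $\square$ are computed after rescaling $B$ to $\square$.

## 4. Interpolation on a thin element

Put $s=(n-1)/2$. Let $\Lambda$ be the square root of the Neumann Laplacian on $B$. We give $H^s(B)$ the interpolation norm $\|(1+\Lambda^2)^{s/2}\cdot\|$. For $z:B\to\mathbb C^n$, write $w_z=\sum_kz_k\,dF_k$.

**Lemma 5.** Let $z\in H^s(B)^n$ satisfy $dw_z\in d\mathcal N_p$. Then $w_z=q+d\varphi$, with $q\in\mathcal N_p$ and $\varphi\in H^{s+1}(B)\subset C(B)$. The function $\psi=\varphi-\Pi\varphi$ does not depend on the decomposition, and
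$$\|\nabla\psi\|_{L^2(B)}\lesssim(h/p)^s\sqrt\ell\,\|\Lambda^sz\|_{L^2(B)} .$$
If $n=2$, then also
$$\|\psi\|_{L^2(B)}\lesssim(h/p)^{3/2}\sqrt\ell\,\|\Lambda^sz\|_{L^2(B)}.$$
The constants depend only on $\Theta$.

*Proof.* The decomposition exists because closed forms on $B$ are exact. Two choices of $\varphi$ differ by a polynomial of degree at most $p$ in each variable, which $\Pi$ reproduces.

Since $dF_k\in\mathcal N_p$, we may subtract the mean of $z$. After a dilation, assume that the longest side of $B$ is $1$. Use normalized measure on $B$ and assume $\|\Lambda^sz\|=1$. The first positive eigenvalue of $\Lambda$ is $\pi$, so $\|z\|_{H^s(B)}\lesssim1$.

The entries of $DF$ are bounded multilinear functions. Thus $DF$ and $DF^{-1}$ are bounded in every $C^k(\square)$.

*Step 1: smooth fields.* For $n=2$, define
$$J_ig=\int_0^{x_i}(I-Q_i)g,\qquad \mathcal Jw=J_1w_1+P_1J_2w_2 .$$
Then $\mathcal J$ vanishes on $\mathcal N_p$. Since $J_i\partial_i=I-P_i$, we have $\mathcal J\,dg=g-\Pi g$ for smooth $g$. Since $P_iJ_i=0$, (2) gives $\|J_ig\|\lesssim p^{-1}\|(I-Q_i)g\|$. Hence
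$$p\|\mathcal Jw\|\lesssim\|(I-Q_1)w_1\|+\|(I-Q_2)w_2\|+\|(I-P_1)w_2\| . \tag{4}$$

For any smooth $v:B\to\mathbb C^n$, put
$$e(v)=\|w_v-\Pi w_v\|+p\|\mathcal Jw_v\|,$$
omitting the last term if $n=3$. Expand $v$ in a cosine series on $B$. Let $v_m$ be the part whose frequencies $\xi$ satisfy $2^m\le(1+|\xi|^2)^{1/2}<2^{m+1}$. Every component $g$ of $w_{v_m}$ satisfies
$$\|\hat\partial^\beta g\|\lesssim2^{m|\beta|}\|v_m\|,\qquad\beta\in\{0,1\}^n .$$
By the second estimate in (2), for $A_i=I-P_i$ or $I-Q_i$ and any smooth $g$,
$$\|A_ig\|\lesssim(2^m/p)^{1/2}\big(\|g\|+2^{-m}\|\hat\partial_ig\|\big). \tag{5}$$

For $n=2$, apply (5) to (4) and to $I-Q_1P_2=(I-Q_1)+Q_1(I-P_2)$. For $n=3$, write
$$I-Q_1P_2P_3=(I-Q_1)+Q_1\big[(I-P_2)+(I-P_3)-(I-P_2)(I-P_3)\big].$$
Apply the first estimate in (2) to the single differences, and apply (5) twice to the double difference. The other components are treated in the same way. In both dimensions we obtain
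$$e(v_m)\lesssim p^{-s}2^{ms}\|v_m\| .$$

Even reflection is bounded on $H^{5/4}(\square)$, so $\sum v_m$ converges in that space. The seminorm $e$ is continuous there, by the trace theorem. Apply Cauchy–Schwarz separately to the terms $m\le m_0$ and $m>m_0$. For every $m_0\ge1$ this gives
$$e(v)\lesssim p^{-s}\Big(\sqrt{m_0}\,\|v\|_{H^s(B)}+2^{-m_0/4}\rho^{5/4}\|v\|_{H^2(\square)}\Big). \tag{6}$$

*Step 2: a crude bound for $\varphi$.* The pullback $\hat w$ of $w_z$ to $\square$ has $H^s(\square)$ norm $O(1)$. Test the polynomial form $g=d\hat w$ against $g\prod_i\hat x_i(1-\hat x_i)$ and integrate by parts. Markov's inequality then gives $\|g\|_\infty\lesssim p^C$.

The Poincaré formula
$$\hat q_i(\hat x)=\int_0^1t\sum_k\hat x_k\,g_{ki}(t\hat x)\,dt$$
defines a form in $\mathcal N_p$ with $d\hat q=g$ and $\|\hat q\|_{C^1(\square)}\lesssim p^C$. We may therefore choose the decomposition so that
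$$\|\varphi\|_{H^{s+1}(\square)}\lesssim p^C .$$

*Step 3: smoothing that preserves $\mathcal N_p$.* Let $0<t\le1/(2\rho)$, and put $T_bx=(1-t)x+tb$ for $b\in B$. Average the pullbacks $T_b^*$ over $b$, using a probability density that is a fixed smooth, compactly supported function on the interior of $\square$. Denote this average by a tilde. Then
$$\tilde w=\tilde q+d\tilde\varphi,\qquad\tilde q\in\mathcal N_p,$$
and $\tilde\varphi$ is smooth. Moreover $\tilde w=w_v$, where $v$ is the average of $A_b\,(z\circ T_b)$ and
$$A_b(x)=(1-t)DF(x)^{-T}DF(T_bx)^T .$$
We have $A_b-I=O(t)$ in $C^1(\square)$. Since $t\rho\le1$, the map $z\mapsto v$ is uniformly bounded on $L^2(B)$ and on $H^1(B)$, and hence on $H^s(B)$. The usual mollifier bound gives $\|v\|_{H^2(\square)}\lesssim t^{-2}$.

The function $\psi_t=\tilde\varphi-\Pi\tilde\varphi$ satisfies $d\psi_t=w_v-\Pi w_v$, and $\psi_t=\mathcal Jw_v$ if $n=2$. It is therefore controlled by (6).

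In both dimensions $H^{s+1}(\square)\subset C^{0,1/2}(\square)\cap H^{3/2}(\square)$. So
$$\|\varphi-\tilde\varphi\|_\infty+\|\varphi-\tilde\varphi\|_{H^1(\square)}\lesssim p^Ct^{1/2}.$$
By (3) and Markov's inequality, $\|\psi-\psi_t\|_{H^1(B)}\lesssim\rho\,p^{C'}t^{1/2}$.

Choose $t=(2p\rho)^{-C_1}$, with $C_1$ so large that the last bound is $O(p^{-2})$. Then choose $m_0=\lceil C_2\ell\rceil$, with $C_2$ so large that (6) gives $e(v)\lesssim p^{-s}\sqrt\ell$. Both estimates follow. $\blacksquare$

## 5. Proof of Theorem 1

Let $\|du\|_*$ denote the $H^{-1/2}(\Gamma)$ norm if $n=2$, and the $L^2(\Omega)$ norm if $n=3$.

We use the regular potential of [BHH, §3], which rests on [ABDG]. It is a bounded linear map $\mathcal R:X\to X$ with $d\mathcal Ru=du$. For $n=3$, $\mathcal Ru$ lies in $H_0^1(\Omega)^3$. For $n=2$, it is the tangential trace of a field in $H^1(\Omega)^3$. In both cases the $H^1$ norm is $O(\|du\|_*)$. Thus $\mathcal Ru$ is in $H^s$ on each patch, and $\mathcal R:X\to L^2(M)$ is compact.

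### The discrete potential

We claim that for each $u\in X_{hp}$ there is $\mathcal R_hu\in X_{hp}$ with
$$d\mathcal R_hu=du,\qquad\|\mathcal Ru-\mathcal R_hu\|_X\lesssim\eta\,\|du\|_* . \tag{7}$$

The pullback of $\mathcal Ru$ to the box of $K$ is $w_{z_K}$, where $z_K$ is the coefficient vector of $G_i^*\mathcal Ru$ composed with $F$. We have
$$\sum_K\|\Lambda^sz_K\|^2\lesssim\sum_i\|G_i^*\mathcal Ru\|^2_{H^s(\Omega_i)}\lesssim\|du\|_*^2 .$$
Indeed, by (1), the first inequality holds for arbitrary fields with the exponents $0$ and $1$. It holds for $s$ by interpolation.

Lemma 5 gives a function $\psi$ on each element. On a common $(n-1)$-dimensional face, the traces of the two decompositions $q+d\varphi$ and $q'+d\varphi'$ agree. So $\varphi-\varphi'$ is a polynomial of degree at most $p$ in each variable on that face, and $\psi=\psi'$ there. For $n=3$ the same argument gives $\psi=0$ on $\Gamma$.

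Hence $\psi\in H^1(M)$, and $\mathcal R_hu:=\mathcal Ru-d\psi$ belongs to $X_{hp}$. For $n=3$, (7) follows by summing Lemma 5. For $n=2$,
$$\|d\psi\|_X\lesssim\|\psi\|_{L^2(\Gamma)}^{1/2}\|\psi\|_{H^1(\Gamma)}^{1/2}\lesssim\frac hp\sqrt\ell\,\|du\|_* .$$

### Density

Traces of smooth fields are dense in $X$ for $n=2$, and compactly supported smooth fields are dense for $n=3$. Let $v$ be such a form.

On a box, $v$ and $dv$ are sums of terms $(g_I\circ F)\,dF_I$ with $g_I$ smooth and $|I|\le2$. Our assumption on $p$ ensures that $\Pi$ reproduces each $dF_I$. After subtracting constants from the $g_I$, the coefficients are $O(h)$ in $H^2(\square)$. By (2), both $v-\Pi v$ and $d(v-\Pi v)$ are $O(h/p)$ in $L^2(M)$.

So the best approximation error of every element of $X$ tends to zero as $\eta\to0$.

### Part (a)

It suffices to prove a uniform discrete inf-sup condition. If it fails, there are spaces $X_k$ with $\eta_k\to0$, and unit vectors $u_k\in X_k$, such that
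$$\sup_{v\in X_k}\frac{|a(u_k,v)|}{\|v\|_X}\to0.$$
By density and non-resonance, $u_k\rightharpoonup0$. Hence $\mathcal Ru_k\to0$ in $L^2(M)$. Testing with $2\mathcal R_hu_k-u_k$ and using (7), we get $a(u_k,2\mathcal Ru_k-u_k)\to0$.

For $n=3$, however,
$$a(u_k,2\mathcal Ru_k-u_k)=\|\operatorname{curl}u_k\|^2+\kappa^2\|u_k\|^2+o(1).$$
For $n=2$, in terms of the currents $j_k$, the same quantity equals
$$\langle S_0\operatorname{div}_\Gamma j_k,\operatorname{div}_\Gamma j_k\rangle+\kappa^2\langle S_0j_k,j_k\rangle+o(1).$$
Both expressions stay away from zero, a contradiction.

### Part (b)

Let $Z$ and $Z_k$ be the kernels of curl in $X$ and $X_k$. By [CFR] (see also [BCDDH, §2]), the assertion follows from density and the following two properties.

*Every $\zeta\in Z$ is a limit of elements of $Z_k$.* Take $v_k\in X_k$ with $v_k\to\zeta$ in $X$. Then $v_k-\mathcal R_hv_k\in Z_k$, and $\|\mathcal R_hv_k\|_X\lesssim\|\operatorname{curl}v_k\|\to0$.

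*Every $X$-bounded sequence $u_k\in X_k$ with $u_k\perp Z_k$ has an $L^2$-convergent subsequence.* Assume $u_k\rightharpoonup u$. The first property gives $u\perp Z$, and (7) gives $\mathcal R_hu_k\to\mathcal Ru$ in $L^2$. Therefore
$$\|u_k\|^2=(u_k,\mathcal R_hu_k)\to(u,\mathcal Ru)=\|u\|^2 ,$$
and the convergence is strong.

### Part (c)

Constants may now depend on $p$. The spline space is a subspace of $X_{hp}$ on the mesh of knot lines. We construct a commuting projection onto it.

Let $b_k$ be the B-spline supported on $[t_k,t_{k+p+1}]$, and let $I_k$ be a longest knot interval in its support. For a continuous piecewise polynomial $g$ of degree $p$, let $c_k(g)$ be the blossom of $g|_{I_k}$ at $(t_{k+1},\dots,t_{k+p})$. Average over the choices of $I_k$ if there are ties. Then
$$\pi g=\sum_k c_k(g)\,b_k$$
is a projection onto the splines [dBF]. It preserves endpoint values and commutes with reversal of the interval. It is local, and bounded in $L^2$ and $L^\infty$, because $|c_k(g)|\lesssim|I_k|^{-1/2}\|g\|_{L^2(I_k)}$.

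Put $Y_k=[t_k,t_{k+p}]$. The derivative $(\pi g)'$ has coefficient $p(c_k-c_{k-1})/|Y_k|$ with respect to the B-spline of degree $p-1$ supported on $Y_k$. For $i\in\{k-1,k\}$, the arguments of $c_i$ lie in $Y_k$, the interval $I_i$ meets $Y_k$, and $|Y_k|\le p|I_i|$. Taylor expansion at a point $y\in I_i\cap Y_k$ gives
$$|c_i(g)-g(y)|\lesssim|Y_k|^{1/2}\|g'\|_{L^2(I_i)} .$$
Hence $|c_k-c_{k-1}|\lesssim|Y_k|^{1/2}\|g'\|_{L^2(t_{k-1},t_{k+p+1})}$. So the map $g'\mapsto(\pi g)'$ is local and bounded in $L^2$. The same argument bounds it in $L^\infty$.

Tensor products of these two maps give a commuting projection $\pi$ from piecewise polynomial forms onto spline forms, which preserves tangential continuity. The operator $\pi\Pi$ is local, is bounded in $L^\infty$, and reproduces constant forms on each patch. This proves density of the spline spaces as $h\to0$.

Let $u$ be a spline form and put $w=\mathcal R_hu$. Then $d\pi w=du$. So $w-\pi w=d\chi$ on each patch, and we can normalize $\chi$ by $\pi\chi=0$. Thus $\chi$ vanishes at the patch corners. Its tangential derivatives match across interfaces, so it is continuous on $\Gamma$. Moreover
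$$\|\chi\|_{L^2}=\|\chi-\pi\chi\|_{L^2}\lesssim h\|d\chi\|_{L^2},\qquad \|d\chi\|_{L^2}\lesssim\|w\|_{L^2}\lesssim(1+\sqrt{h\ell})\,\|du\|_* .$$
It follows that $\|\mathcal Ru-\pi w\|_X\lesssim(\sqrt h+\eta)\|du\|_*$. The proof of (a) applies with $\pi\mathcal R_h$ in place of $\mathcal R_h$. $\blacksquare$

## 6. Proof of Theorem 2

We work in a neighbourhood of $M$ where the equations hold. For small $c$, the following geometric facts hold because $\mathcal T$ is finite.

- The ball $\mathbb B(x,c\,r(x))$ meets $\Gamma$ in at most one flat disc.
- If $x_0$ is an interior point of an edge, then $\mathbb B(x_0,cR(x_0))$ meets no other edge. In this ball, $D$ coincides with a wedge along that edge, or with $\mathbb R^3$.

### Step 1: isotropic estimates

In a Lipschitz polyhedron, the spaces $H_0(\operatorname{curl})\cap H(\operatorname{div})$ and $H(\operatorname{curl})\cap H_0(\operatorname{div})$ embed in $H^{s_0}$ for some $s_0>1/2$ [ABDG, Proposition 3.7]. After a cutoff, this applies to $E$ and $H$ respectively. So $E,H\in H^{s_0}\subset L^q$ near $M$, for some $q\in(3,\infty)$. Put $\alpha_0=1-3/q>0$.

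Both fields are smooth up to the open faces, by the usual regularity of div–curl systems. They satisfy
$$(-\Delta-\kappa^2)E=f+\kappa^{-2}\nabla\operatorname{div}f,\qquad(-\Delta-\kappa^2)H=\operatorname{curl}f .$$
On a face $\{x_3=0\}$, they satisfy
$$E_1=E_2=H_3=0,\qquad\partial_3E_3=-\kappa^{-2}\operatorname{div}f,\qquad\partial_3H_1=f_2,\qquad\partial_3H_2=-f_1 .$$
These are scalar Dirichlet and Neumann problems with analytic data. Rescale the classical analytic estimates in a ball or half-ball ([MN]; see also [CDN, §1]) to radius $c\,r(x)$. This gives
$$|\partial^\beta V(x)|\le C^{1+|\beta|}\beta!\,r^{-|\beta|}\Big(r^{-3/2}\|V\|_{L^2(D\cap\mathbb B(x,cr))}+\sup|f|\Big), \tag{8}$$
where the supremum is over a fixed complex neighbourhood of $M$. By Hölder's inequality, $V$ continues holomorphically, with
$$|V(x+\zeta)|\lesssim r(x)^{\alpha_0-1}\qquad(\zeta\in\mathbb C^3,\ |\zeta|<c\,r(x)). \tag{9}$$
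This proves the theorem in any region where $r\gtrsim R$.

### Step 2: derivatives along an edge

Let $W$ be an infinite wedge with edge direction $\tau$, or $W=\mathbb R^3$. We claim that
$$\|\partial_\tau v\|\le\|\operatorname{curl}v\|+\|\operatorname{div}v\|\qquad\text{for } v\in H_0(\operatorname{curl},W)\cap H(\operatorname{div},W). \tag{10}$$
By convolution in the direction $\tau$, we may assume that all $\partial_\tau^kv$ lie in the same space. Apply the identity
$$\partial_\tau v=\nabla(v\cdot\tau)+(\operatorname{curl}v)\times\tau \tag{11}$$
to the zero extension of $v$. It shows that $v\cdot\tau\in H_0^1(W)$. Two integrations by parts give
$$\|\partial_\tau v\|^2=(\partial_\tau v\cdot\tau,\operatorname{div}v)+((\operatorname{curl}v)\times\tau,\partial_\tau v),$$
which proves (10).

Let $x_0$ be an interior point of an edge. Put $t_0=cR(x_0)\le1$ and $W_t=D\cap\mathbb B(x_0,t)$. For $0<\delta<t\le t_0$, take a cutoff $\chi$ supported in $\mathbb B(x_0,t)$, equal to $1$ on $\mathbb B(x_0,t-\delta)$, with $|\nabla\chi|\lesssim\delta^{-1}$. Testing the equation with $\chi^2E$ gives
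$$\|\chi\operatorname{curl}E\|\lesssim\delta^{-1}\|E\|_{L^2(W_t)}+\|f\|_{L^2(W_t)} . \tag{12}$$
Since $\operatorname{div}E=-\kappa^{-2}\operatorname{div}f$, applying (10) to $\chi E$ yields
$$\|\partial_\tau E\|_{L^2(W_{t-\delta})}\lesssim\delta^{-1}\|E\|_{L^2(W_t)}+\|f\|_{H^1(W_t)} . \tag{13}$$

Difference quotients of $E$ in the direction $\tau$ satisfy the same boundary condition. By (13) and (12), they are locally bounded in $H(\operatorname{curl})$. So $\partial_\tau E$ is again a solution, with source $\partial_\tau f$. Iterating (13) with $\delta=t_0/(2k)$ gives
$$\|\partial_\tau^kE\|_{L^2(W_{t_0/2})}\le\Big(\frac{Ck}{t_0}\Big)^k\|E\|_{L^2(W_{t_0})}+C\sum_{i<k}\Big(\frac{Ck}{t_0}\Big)^{k-1-i}\|\partial_\tau^if\|_{H^1(W_{t_0})}.$$
Since $f$ is analytic, the right side is at most $C_1^{k+1}k!\,R(x_0)^{-k}$.

### Step 3: combining the estimates

Suppose that $r(x)/R(x)$ is sufficiently small, and let $x_0$ be the nearest point of $\Sigma$. Apply (8) to the solution $\partial_\tau^kE$. By Step 2,
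$$|\partial^\beta\partial_\tau^kE(x)|\le C^{1+|\beta|+k}\beta!\,k!\;r^{-3/2-|\beta|}R^{-k}.$$
So the Taylor series of $E$ and $H$ converge on $x+U_c(x)$, and are $O(r^{-5/2})$ there.

Fix $|\zeta|<c\,r(x)$, and consider $t\mapsto V(x+\zeta+t\tau)$ on the disc $|t|<cR(x)$. For real $t$ we have $x+t\tau\in\overline D$ and $r(x+t\tau)=r(x)$. Hence (9) bounds this function by $Cr^{\alpha_0-1}$ on the real diameter.

Apply the two-constants theorem in the upper and lower half-discs. At points with $|t|\le\theta cR$, the harmonic measure of the semicircle is $O(\theta)$. So the function is $O(r^{\alpha_0-1-C\theta})$ there. Taking $\theta$ small proves the theorem with $\alpha=\alpha_0/2$. The derivative bounds are Cauchy's estimates. $\blacksquare$

We also need the values of the fields on the edges.

**Lemma 6.** Let $e$ be an edge with direction $\tau$. In the region of $\overline D$ where $\operatorname{dist}(x,e)\le cR(x)$, the function $V\cdot\tau$ extends continuously to the open edge and satisfies $|V\cdot\tau|\lesssim R^{\alpha-1}$.

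*Proof.* The field $\operatorname{curl}V$ is $H$ or $\kappa^2E+f$. By (11) and Theorem 2, $|\nabla(V\cdot\tau)|\lesssim r^{\alpha-1}/R$ in this region. Integrate towards the edge along radial segments, starting where $r\simeq R$. This gives the bound and locally uniform radial limits. The variation along a circular arc of radius $r$ is $O(r^\alpha/R)$, so the limit is independent of the direction. $\blacksquare$

## 7. Proof of Theorem 3

### The mesh

Put $\varepsilon=\sigma^L$. On each barycentric simplex, $r\simeq y$ and $R\simeq x$ in the coordinates of $T$.

The cells are indexed by $0\le k\le m\le L$. Each is the image under $\operatorname{diag}(\sigma^k,\sigma^m,\sigma^m)$ of one of four fixed polytopes:

| Indices | Polytope |
|---|---|
| $k<m<L$ | $[\sigma,1]\times\{\sigma\le y\le1,\ 0\le z\le y\}$ |
| $k<m=L$ | $[\sigma,1]\times\{0\le z\le y\le1\}$ |
| $k=m<L$ | $\{\sigma\le y\le x\le1,\ 0\le z\le y\}$ |
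| $k=m=L$ | $T$ |

For $n=2$, omit $z$. The splitting by vertex averages gives nondegenerate multilinear elements. This is standard for intervals, triangles, convex quadrilaterals and tetrahedra, and it passes to products. The third polytope is the image of a triangle times $[0,1]$ under $(x,y,t)\mapsto(x,y,ty)$. This map is nondegenerate there, and it preserves vertex averages and the multilinearity of the elements.

The mesh is conforming, because the affine maps of adjacent barycentric simplices agree on the corresponding face of $T$. When $k<m$, the elements are products with the $x$-direction. So (1) holds uniformly, with box sides $(\sigma^k,\sigma^m,\sigma^m)$. Consequently
$$N\lesssim L^2p^n\lesssim p^{n+2},\qquad h\le1,\qquad\rho\le\varepsilon^{-1},\qquad\eta\lesssim p^{-1/2}.$$
Theorem 1 therefore applies for large $p$. It remains to approximate the solution.

### The interpolant of the solution

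The patch maps are affine, so we absorb them into $F$. In case (C), put $V=E$.

In case (S), the jump relation [BH] says that $u$ is, up to sign, the pullback to $\Gamma$ of the jump $V=[H]$. Then $du$ is, with the same sign, the normal component of $\kappa^2[E]$. These weak traces agree with the pointwise ones and lie in $L^2(\Gamma)$, because $E,H\in H^{s_0}$ on each side.

In both cases Theorem 2 applies to the fields that define $u$ and $du$. Let $w$ be the pullback of $u$ to the box of an element $K$.

**Elements that do not meet $\Sigma$.** Here $r\simeq\sigma^m$ and $R\simeq\sigma^k$ on $K$, and $K\subset x+U_C(x)$ for every $x\in K$. The inclusion is clear if the nearest edge is the one belonging to the barycentric simplex. Otherwise $x$ is within $O(r)$ of two edges, so $R\lesssim r$ and the inclusion again holds.

Since $F$ is multilinear, a complex displacement of size $\theta$ in $\square$ changes $F$ by a combination of the vectors from $x$ to the vertices of $K$, with coefficients $O(\theta)$. For small fixed $\theta$, this change lies in $U_c(x)$. By Theorem 2, the coefficients of $w$ and $dw$ are holomorphic and $O(\sigma^{m(\alpha-1)})$ on a fixed complex neighbourhood of $\square$.

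Polynomial approximation of analytic functions, together with (3), now gives $\gamma_1>0$ such that
$$|u-\Pi u|+|d(u-\Pi u)|\lesssim p^{2n}e^{-\gamma_1p}\,r^{\alpha-1}\quad\text{on }K. \tag{14}$$

**Elements that meet $\Sigma$.** Here $m=L$, and $K\cap\Sigma$ is exactly one edge of $K$, of length $\gtrsim\varepsilon$. Write $\hat x=(\hat x_1,\hat x')$, with coordinates chosen so that this edge is $S_0=\{\hat x'=0\}$. Then $r\simeq\varepsilon|\hat x'|$, and so
$$|w|+|dw|\lesssim\varepsilon^{\alpha-1}|\hat x'|^{\alpha-1}.$$
This bound is integrable on every face of positive dimension other than $S_0$.

On $S_0$, the interpolant needs only the tangential component $w_1$, which Lemma 6 defines. Its absolute value has average $O(\varepsilon^{\alpha-1})$ on $S_0$. So $\Pi w$ and $\Pi\,dw$ are defined, and (3) gives
$$|\Pi w|+|\Pi\,dw|\lesssim p^{2n}\varepsilon^{\alpha-1}.$$

We must check that $d\Pi w=\Pi\,dw$. Let
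$$D_t\hat x=\big(\hat x_1,\ (1-t)\hat x'+t(1,\dots,1)\big).$$
The form $D_t^*w$ is smooth on the closed box, so the identity holds for it. Let $t\to0$. Since $D_t$ does not decrease $|\hat x'|$, dominated convergence applies on every relevant face other than $S_0$.

On $S_0$, the vector $\partial_1F(D_t\hat x)$ is a fixed multiple of $\tau$ plus $O(t)$. The $O(t)$ term contributes $O(t^\alpha)$. The main term converges pointwise by Lemma 6. It is dominated by a constant times $R^{\alpha-1}$, which is integrable on the edge. Indeed, the bound $|V\cdot\tau|\lesssim R^{\alpha-1}$ holds on all of $K$, since $r\simeq R$ outside the region of Lemma 6. This proves the identity.

Since $r\lesssim\varepsilon$ on $K$, we conclude that
$$|u-\Pi u|+|d(u-\Pi u)|\lesssim p^{2n}\varepsilon^{\alpha/2}\,r^{\alpha/2-1}\quad\text{on }K. \tag{15}$$

**Conformity.** The tangential data used by $\Pi$ agree on common faces. On $\Sigma$ this follows from Lemma 6. In case (C) these data vanish on $\Gamma$, including its edges, by continuity. Hence $\Pi u\in X_{hp}$.

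### Conclusion

Since $L\ge\mu p$, estimates (14) and (15) give $\gamma_2>0$ with
$$|u-\Pi u|+|d(u-\Pi u)|\lesssim e^{-\gamma_2p}\,r^{\alpha/2-1}\quad\text{on }M\setminus\Sigma .$$
For $n=3$, the weight $r^{\alpha/2-1}$ is in $L^2(\Omega)$.

For $n=2$, put $\theta=\frac12-\frac\alpha4$. Hardy's inequality on each triangle gives $\|r^{-\theta}v\|_{L^2(\Gamma)}\lesssim\|v\|_{H^{1/2}(\Gamma)}$. By duality, $\|g\|_{H^{-1/2}(\Gamma)}\lesssim\|r^\theta g\|_{L^2(\Gamma)}$. The resulting weight $r^{\theta+\alpha/2-1}=r^{\alpha/4-1/2}$ is in $L^2(\Gamma)$.

In both cases, therefore,
$$\inf_{v\in X_{hp}}\|u-v\|_X\lesssim e^{-\gamma_2p}. \tag{16}$$
Theorem 1(a) and $N\lesssim p^{n+2}$ give the two stated error bounds.

Finally, let $\lambda>0$ be a Maxwell eigenvalue. Define $A:X\to X$ by $(Au,v)_X=(u,v)$. Let $\mathcal P$ be the $X$-orthogonal projection onto $X_{hp}$. The operator $A_p=\mathcal PA$ is self-adjoint on $X_{hp}$, and its eigenvalues are $(1+\lambda_{hp})^{-1}$, where $\lambda_{hp}$ runs over the Galerkin eigenvalues.

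Estimate (16) did not use non-resonance, so it holds for every eigenfunction $E$ of $\lambda$. Hence
$$\big\|\big(A_p-(1+\lambda)^{-1}\big)\mathcal PE\big\|_X=\|\mathcal PA(\mathcal PE-E)\|_X\lesssim e^{-\gamma_2p}\|E\|_X .$$
By Theorem 1(b), for large $p$ a small fixed neighbourhood of $\lambda$ contains exactly as many Galerkin eigenvalues as the multiplicity of $\lambda$. The spectral theorem now bounds their errors, and the gap between the exact and discrete eigenspaces, by $Ce^{-\gamma_2p}$. The absence of spurious modes is Theorem 1(b). $\blacksquare$
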